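\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cvP}{\stackrel{P}{\longrightarrow}}
\newtheorem{Th}{Theorem}
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{rmq}{Remark}

\title[The exact localization threshold]{The exact localization threshold of a diagonal matrix under a small random perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a large diagonal matrix with i.i.d.\ entries, perturbed by a small symmetric matrix whose entries are i.i.d.\ with an arbitrary symmetric law. This law may depend on the dimension $n$ and need not have any moment. We prove that the eigenvectors are spread over about $1+n\Gamma_n$ coordinates, where $\Gamma_n$ is read off the norm of an explicit integral operator in one variable. This locates the Anderson transition with its exact constant and gives the fractal dimension of the eigenvectors in the extended phase. In the localized phase the eigenvalues have Poisson statistics. We deduce the predicted transition lines of the L\'evy and log-normal Rosenzweig--Porter ensembles, and an explicit mobility edge for Cauchy perturbations.
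\end{abstract}

\maketitle

\section{Introduction}

How large can a random perturbation be before the eigenvectors of a matrix stop resembling the unperturbed ones, and how far do they spread afterwards? For a random diagonal matrix this is Anderson's question \cite{A}, whose mean-field version goes back to Rosenzweig and Porter \cite{RP}. Benaych-Georges, Enriquez and Micha\"{\i}l \cite{BEM} expanded the empirical spectral distribution of a diagonal matrix under a small perturbation with independent entries, and found a succession of perturbative regimes. On that macroscopic scale, perturbation theory applies as long as the perturbation is small. On the scale of single eigenvalues it breaks down much earlier. In this text we locate the breakdown exactly, whatever the law of the entries, and we find the size of the eigenvectors beyond it.

Let $D_n$ be an $n\times n$ diagonal matrix with i.i.d.\ entries of density $\rho$. Let $X_n$ be a small symmetric matrix whose off-diagonal entries are independent copies of a symmetric random variable $h=h^{(n)}$, and put
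$$H_n:=D_n+X_n.$$
The answer depends on the law of $h$ only through the kernel
\begin{equation}\label{kernel}
K_n(s,t):=n\,\E\Big[\min\big(|h|,\,h^2e^{(s+t)/2}\big)\,;\ |h|\le e^{-|s-t|/2}\Big],\qquad s,t\ge0 .
\end{equation}
Let $\Lambda_n(T)$ be its operator norm on $L^2(0,T)$. Given an energy $E$, define a width $\Gamma_n$ by $\rho(E)\Lambda_n(\log\frac1{\Gamma_n})=1$. If $N_n$ is the number of coordinates carrying an eigenvector with eigenvalue near $E$, we prove, informally, that
\begin{align}
&N_n\approx1\text{ and the eigenvalues are Poisson}&&\text{if }\ \Gamma_n\ll n^{-1},\\
&N_n\approx n\Gamma_n&&\text{if }\ \Gamma_n\gg n^{-1}.
\end{align}
The transition therefore takes place at
\begin{equation}\label{threshold}
\rho(E)\,\Lambda_n(\log n)=1 .
\end{equation}

Two rules of thumb are commonly used for such matrices (see \cite{KKAI,BT}).
\begin{itemize}
\item \emph{Anderson's count of resonances} predicts localization when $n\E[|h|\wedge1]\to0$.
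\item \emph{Fermi's golden rule} predicts a width of order $n\E[h^2\wedge1]$.
\end{itemize}
Both are right for Wigner matrices, and neither is right in general. For instance, let $h$ be a standard Cauchy variable multiplied by $c/(n\log^2n)$. The first rule predicts localization and the second predicts $N_n=n^{1-o(1)}$. We find that the eigenvectors are localized when $8c\rho(E)<\pi^3$, and that when $8c\rho(E)>\pi^3$,
$$N_n=n^{D+o(1)},\qquad D=1-\sqrt{\frac{\pi^3}{8c\,\rho(E)}} .$$

An intermediate phase with $1\ll N_n\ll n$ was predicted for Gaussian $h$ in \cite{KKCA}. It was established by von Soosten and Warzel \cite{SW2} and, for Wigner matrices, by Benigni \cite{Be}. In the Gaussian case, Poisson statistics below the transition are proved in \cite{SW1}, GOE statistics above it in \cite{LSY}, and finer eigenvector statistics are studied in \cite{FSS}. Cipolloni, Erd\H{o}s and Henheik \cite{CEH} treat a Wigner perturbation of an arbitrary Hermitian matrix. These works concern light-tailed entries, for which the self-energy concentrates. Broadly distributed entries have been proposed as more realistic models of many-body systems, and studied by non-rigorous methods: see Monthus \cite{Mo} and Biroli and Tarzia \cite{BT} for power laws, Khaymovich, Kravtsov, Altshuler and Ioffe \cite{KKAI} for log-normal laws, and Kutlin and Khaymovich \cite{KK} for a general computation of exponents. To our knowledge, neither the dimensions nor the transition lines predicted there had been proved, and the criterion \eqref{threshold} is new. Rigorous mobility edges are known for trees and regular graphs of large fixed degree \cite{Ba,AL,LP} and for L\'evy matrices \cite{ABL}. Those results rest on a fixed limiting operator on a tree. Here there is no such operator, and the size $n$ enters the threshold itself.

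Sections \ref{sec:main} to \ref{sec:tree} contain the statements, the examples and the origin of the kernel. Section \ref{sec:strategy} outlines the proofs, which occupy the remaining sections and the appendix.

\medskip
{\bf Notations.} We put $L:=\log n$. We write $a_n\ll b_n$ if $a_n/b_n\to0$, and $a_n\asymp b_n$ if this ratio stays between two positive constants. Convergence in probability is denoted by $\cvP$. The constants $C$ do not depend on $n$.

\section{Main results}\label{sec:main}

\subsection{Definition of the model and assumptions}
Let $D_n=\operatorname{diag}(V_1,\dots,V_n)$ and let $X_n=(h_{ij})$ be real symmetric with zero diagonal. The variables $V_i$ and $h_{ij}$, $i<j$, are independent. We fix $E\in\R$ and assume that:
\begin{enumerate}
\item[(a)] the $V_i$ have a density $\rho$ with $\rho(v)\le C/(1+v^2)$, which is continuous and positive at $E$;
\item[(b)] the $h_{ij}$ are copies of a variable $h$, whose law is symmetric and may depend on $n$;
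\item[(c)] the size $\eps_n$ of the perturbation, defined by $\eps_n^2:=n\,\E[h^2\wedge1]$, satisfies $\eps_n=O(1/\log n)$.
\end{enumerate}

Let $\lambda_k$ and $\psi_k$ be the eigenvalues and orthonormal eigenvectors of $H_n$. The local statistics are described by the point process
$$\Xi_n:=\sum_k\delta_{n(\lambda_k-E)} .$$
Let $I_n$ be any intervals of positive length whose endpoints tend to $E$, at any speed. We pick an eigenvector $\psi$ with eigenvalue in $I_n$, then a coordinate $i$ with probability $\psi(i)^2$, and we set $N_n=\psi(i)^{-2}$. Precisely, $N_n\ge1$ has the law given by
\begin{equation}\label{defN}
\E f(N_n)=\frac{\E\sum_{k:\,\lambda_k\in I_n}\sum_i\psi_k(i)^2\,f\big(\psi_k(i)^{-2}\big)}{\E\,\#\{k:\lambda_k\in I_n\}} .
\end{equation}

\subsection{Main results}
The function $\Lambda_n$ is continuous and nondecreasing. For $\theta>0$ we put
$$\Gamma_n(\theta):=\exp\big(-\inf\{T\ge0:\ \theta\Lambda_n(T)\ge1\}\big),$$
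which is $0$ if the set is empty. We also use the nondecreasing function
$$M_n(T):=K_n(T,T)=n\,\E\big[\min(|h|,h^2e^T);\ |h|\le1\big].$$
We have $K_n(s,t)\le M_n(\frac{s+t}2)\le\eps_n^2e^{(s+t)/2}$, and $K_n\ge M_n(T)-\eps_n^2e^{A/2}$ on $[T,T+A]^2$. Hence
\begin{equation}\label{LM}
\Gamma_n(\theta)\le\theta\eps_n^2,\qquad \Lambda_n(T)\le2\int_0^TM_n,\qquad \Lambda_n(T+A)\ge A\big(M_n(T)-\eps_n^2e^{A/2}\big).
\end{equation}

\begin{Th}[Size of the eigenvectors]\label{th:vec} Assume (a), (b), (c).
\begin{itemize}
\item {\bf Upper bound:} for every $\theta>\rho(E)$ and every sequence $\omega_n\to\infty$,
$$\frac{N_n-1}{1+\omega_n\,n\Gamma_n(\theta)}\cvP0 .$$
\item {\bf Lower bound:} for every $\theta\in(0,\rho(E))$,
$$\Pp\Big(N_n\ge\frac{n\Gamma_n(\theta)}{\log^{16}n}\Big)\longrightarrow1 .$$
\end{itemize}
\end{Th}

\begin{Th}[Localized phase]\label{th:poisson}
Assume (a), (b), (c) and $n\Gamma_n(\theta)\to0$ for some $\theta>\rho(E)$. Then $N_n\cvP1$, and $\Xi_n$ converges in distribution to the Poisson process of intensity $\rho(E)$.
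\end{Th}

When $M_n$ passes quickly from small to large values, the logarithms can be removed and the Poisson law fails. We call a sequence $T_n$ a \emph{transversal crossing} if $1\ll e^{T_n}\ll n$ and if, for every $\omega_n\to\infty$,
$$\int_{[0,\,T_n-\omega_n]}M_n(t)\ud t+\int_{[T_n+\omega_n,\,L]}\frac{\mathrm dt}{M_n(t)}\longrightarrow0 .$$

\begin{Th}[Transversal case]\label{th:trans}
Assume (a), (b), (c), and let $T_n$ be a transversal crossing. Then $N_n/(ne^{-T_n})$ and its inverse are tight, and no limit point of $\Xi_n$ is a Poisson process.
\end{Th}

\begin{rmq}[Fractal dimension]
We say that the eigenvectors have \emph{dimension} $D$ if $\log N_n/\log n\cvP D$. By Theorem \ref{th:vec}, this holds with $D=(1-\tau(\rho(E)))_+$ whenever $\Gamma_n(\theta)=n^{-\tau(\theta)+o(1)}$ with $\tau$ continuous at $\rho(E)$. Then, for each $c>0$, a typical eigenvector has almost all its mass on $n^{D+c}$ coordinates, and almost none on any set of $n^{D-c}$ coordinates. Since $\Pp(N_n>x)\le n/x$, the mean $\E\log N_n$ of the entropy $-\sum_i\psi(i)^2\log\psi(i)^2$ is $(D+o(1))\log n$. So $D$ is the exponent $D_1$ of the physics literature.
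\end{rmq}

\begin{rmq}[What is not proved]
One expects GOE statistics in the whole extended phase. We only prove that the statistics are not Poisson, and only in the transversal case. We also say nothing at the critical constant itself.
\end{rmq}

\section{Examples}

Below, $\xi$ is a symmetric variable with a fixed law, and ``localized'' means that Theorem \ref{th:poisson} applies. By \eqref{LM}, this is so whenever $\sup_TM_n(T)\ll1/L$.

\subsection{Perturbation by a Wigner matrix}
Let $h=\sigma_n\xi/\sqrt n$, with $\E\xi^2=1$ and $\sigma_n=O(1/L)$. Then $\eps_n\asymp\sigma_n$ and $M_n(t)\asymp\min(\sigma_n^2e^t,\sigma_n\sqrt n)$. The model is localized if $n\sigma_n^2\to0$, and $N_n$ is tight if $n\sigma_n^2$ is bounded. If $n\sigma_n^2\to\infty$, however slowly, $\log\sigma_n^{-2}$ is a transversal crossing and $N_n$ has exact order $n\sigma_n^2$.

\subsection{Perturbation by a L\'evy matrix}
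Let $h=n^{-\gamma/\mu}\xi$, with $\gamma>1$, $0<\mu<2$ and $\Pp(|\xi|>x)\sim cx^{-\mu}$. If $\mu\le1$, then $M_n\le Cn^{1-\gamma}L$ and the model is localized. If $\mu>1$,
$$M_n(t)\asymp\min\big(n^{1-\gamma}e^{(\mu-1)t},\,n^{1-\gamma/\mu}\big).$$
The model is then localized for $\gamma>\mu$. For $\gamma<\mu$, Theorem \ref{th:trans} applies and
$$D=\frac{\mu-\gamma}{\mu-1}.$$
These are the transition line and the dimension predicted in \cite{BT}.

\subsection{Perturbation by a log-normal matrix}
Let $\log|h|$ be Gaussian with mean $-\gamma L/2$ and variance $p\gamma L/2$, where $p,\gamma>0$. By Laplace's method, $M_n(\tau L)=n^{F(\tau)+o(1)}$ and $\eps_n^2=n^{F(0)+o(1)}$, with
$$F(\tau)=\max_{\alpha\ge0}\Big\{1-\alpha-(\alpha-\tau)_+-\frac{(\alpha-\gamma/2)^2}{p\gamma}\Big\}.$$
One has $F(0)<0$ if and only if $\gamma>\gamma_{\rm E}$, and $F(\infty)<0$ if and only if $\gamma>\gamma_{\rm A}$, where
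$$\gamma_{\rm E}=\begin{cases}1/(1-p)&p\le1/2,\\4p&p\ge1/2,\end{cases}\qquad
\gamma_{\rm A}=\begin{cases}4/(2-p)&p\le1,\\4p&p\ge1.\end{cases}$$
The model is thus localized for $\gamma>\gamma_{\rm A}$. Let $\gamma_{\rm E}<\gamma<\gamma_{\rm A}$. The maximum is attained at the point of $[\gamma(\frac12-p),\frac\gamma2(1-p)]$ closest to $\tau$, and the only zero of $F$ is $1-D$, where
$$D=\begin{cases}2-\gamma(1-p)&\text{if }\gamma\le2,\\[2pt]
\frac14\Big(\sqrt{p\gamma}+\sqrt{4-(2-p)\gamma}\Big)^2&\text{if }\gamma\ge2 .\end{cases}$$
By Pr\'ekopa's theorem, $\log M_n$ is concave. Its slope is therefore at least some $c>0$ on $[0,(1-D+c)L]$, and the solution of $M_n(T_n)=1$ is a transversal crossing. So the dimension is $D$. It jumps from $p/(2-p)$ to $0$ at $\gamma_{\rm A}$.

This proves the line $\gamma_{\rm A}$ and the existence of a jump, both predicted in \cite{KKAI}. The value $2-\gamma/\gamma_{\rm E}$ given in \cite[Eq.~(26)]{KKAI} is correct for $\gamma\le2$ and too large for $\gamma>2$. This model was revisited heuristically in \cite[App.~C]{BT} and \cite[Sec.~6]{KK}, and we claim no priority for the formula itself.

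\subsection{Perturbation by a Cauchy matrix}
Let $h=c\,\xi/(nL^2)$ with $\xi$ standard Cauchy, so that $\eps_n\asymp1/L$. A direct integration gives
$$\frac{2c}{\pi L^2}\big(\min(s,t)-1\big)\le K_n(s,t)\le\frac{2c}{\pi L^2}\big(\min(s,t)+1\big),$$
the upper bound for all $s,t$ and the lower bound for $s,t\le L$. The kernel $\min(s,t)$ has norm $4T^2/\pi^2$ on $L^2(0,T)$. Hence $\limsup\Lambda_n(\tau L)\le8c\tau^2/\pi^3$, with convergence for $\tau\le1$. This gives the mobility edge $\rho(E)=\pi^3/(8c)$ and the dimension stated in the introduction.

\subsection{A law with a borderline tail}
Let $h=\kappa\xi/n$ with $\Pp(|\xi|>x)\sim1/(x\log^2x)$. Again $\eps_n\asymp1/L$. Both $\E[|\xi|;|\xi|>x]$ and $\E\min(|\xi|,\xi^2/x)$ are equivalent to $1/\log x$. So, for any $c>0$, we have $K_n(L-s,L-t)\le(2\kappa+c)/(s+t)$ when $s,t$ exceed a large constant. Likewise $K_n(L-s,L-t)\ge(2\kappa-c)/(s+t)$ on $[\beta^2L,\beta L]^2$ for small $\beta$ and large $n$. The kernel $1/(s+t)$ is scale invariant and has norm $\pi$ on $L^2(0,\infty)$. Therefore $N_n$ is tight if $2\pi\kappa\rho(E)<1$, and is at least a positive power of $n$ if $2\pi\kappa\rho(E)>1$. With a finite variance, $N_n$ would be tight for every $\kappa$.

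\section{Relation to the Anderson model on a tree}\label{sec:tree}

This section is heuristic and is not used in the proofs. On a tree, the imaginary part $y$ of the self-energy obeys the recursion of Abou-Chacra, Anderson and Thouless \cite{ACAT}. A site with value $y=e^{-s}$ and detuning $v$ passes to a neighbour, through an entry $|h|=e^{-a}$, the value
$$e^{-t}=\frac{h^2y}{v^2+y^2}.$$
For $\max(y,h^2)\ll|v|\ll1$, the density of $t$ is $\rho(E)|h|e^{(t-s)/2}$. This range of $v$ corresponds to the triangle inequalities
$$|s-t|\le2a\le s+t .$$
The factors $e^{(t-s)/2}$ cancel along a path, and what remains is the main part of $\rho(E)K_n$. The entries with $2a>s+t$ contribute through their second moment, as in the golden rule.

For a graph of large degree $d$ with hopping $b$, the norm on the whole half-line is about $4db\log(1/b)$. This gives the threshold of \cite{ACAT}, proved by Bapst \cite{Ba}. In a finite matrix, a width smaller than the level spacing $1/n$ cannot be sustained, which restricts $s$ to $[0,\log n]$. Cut-offs in the variable $\log y$ are familiar from the physics of random regular graphs, see \cite{TM}.

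\section{Strategy of the proof}\label{sec:strategy}

In Section \ref{sec:self} we show that the imaginary part of the self-energy is of order $\Gamma_n$, down to the scale of the level spacing. We never approximate the matrix by a tree.

The upper bound refines the fractional moment method of Aizenman and Molchanov \cite{AM}. We write $\sqrt y$ as an integral of concave functions $\phi_s(y)$, each attached to one scale $y=e^{-s}$. The expectations of these functions satisfy a linear inequality in $L^2(\mathrm ds)$ whose leading operator is bounded by $\rho(E)K_n$.

The lower bound counts resonances and argues by contradiction, in the spirit of Aizenman and Warzel \cite{AW}. The obstacle is that the relevant resonances are rare, and their number is not known to concentrate. We avoid it by adding $\log^2n$ new sites to the matrix. If the self-energy is too small, we can bound from below the probability that they form a resonant path. Such a path can be recovered from the unlabelled matrix, so exchangeability bounds the same probability from above. The two bounds are incompatible when $\rho(E)\Lambda_n>1$.

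In Sections \ref{sec:vec} and \ref{sec:stat}, spectral averaging turns these estimates into the three theorems.

\section{The self-energy}\label{sec:self}

\subsection{Two statements}
We keep the law $h=h^{(n)}$ but allow any number of sites. For a finite set $B$ of sites, $H_B$ is the corresponding matrix and $G_B=(H_B-z)^{-1}$, where $z=E_n+\ii\eta$ and $E_n\to E$. For $i,j\notin B$ we put
$$\bh_i:=(h_{li})_{l\in B},\qquad \Sigma_{ij}:=\langle\bh_i,G_B\bh_j\rangle,\qquad y_i:=\eta+\Im\Sigma_{ii},$$
where $\langle\cdot,\cdot\rangle$ is bilinear. We write $\Sigma=\Sigma(z)$ and $y$ when only one site is added. If $S\cap B=\emptyset$, Schur's formula gives, for any vector $\xi$ indexed by $B\cup S$,
\begin{align}
G_{B\cup S}|_{S\times S}&=A^{-1},&& A:=H_S-z-(\Sigma_{ij})_{i,j\in S},\label{schur}\\
\langle\xi,G_{B\cup S}\xi\rangle&=\langle\xi_B,G_B\xi_B\rangle+\langle r,A^{-1}r\rangle,&& r_i:=\xi_i-\langle\bh_i,G_B\xi_B\rangle .\label{schur2}
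\end{align}
Let $|B|\le n$ and $\eta\ge1/n$. The row $\bh_i$ has an entry of modulus $>1$ with probability at most $\eps_n^2$. When such entries are set to $0$, the mean of $\langle\bh_i,|G_B|\bh_i\rangle$ given $H_B$ is at most $\eps_n^2\Tr|G_B|/n$. By Lemma \ref{lem:apriori}(iii) and (c),
\begin{equation}\label{small}
|\Sigma_{ii}|\le\langle\bh_i,|G_B|\bh_i\rangle\cvP0 .
\end{equation}

In the next two statements, $|B|$ is $n-1$ or $n-2$.

\begin{propo}\label{prop:up}
Let $1/n\le\eta\ll1$, $\theta>\rho(E)$ and $\omega_n\to\infty$. Then
$$\frac{\Im\Sigma}{\eta+\omega_n\Gamma_n(\theta)}\cvP0 .$$
\end{propo}

\begin{propo}\label{prop:low}
Let $1/n\ll\eta\ll1$.
\begin{enumerate}
\item[(i)] If $T_n\ge0$ and $\int_{[T_n,L]}\mathrm dt/M_n(t)\to0$, then $\Pp(y\le e^{-T_n}/2)\to0$.
\item[(ii)] If $n\eta\ge L^4$ and $\theta<\rho(E)$, then $\Pp(y\le\Gamma_n(\theta)L^{-12})\to0$.
\end{enumerate}
\end{propo}

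In the proofs, $n$ is large, $\eps=\eps_n$, and $m$ is the measure on $[0,\infty)$ defined by
$$\int f\ud m=n\,\E\big[|h|\,f(\log(1/|h|));\ 0<|h|\le1\big].$$
It satisfies $m([0,T])\le M_n(T)\le\eps^2e^T$.

\subsection{Proof of Proposition \ref{prop:up}}
By \eqref{LM}, after decreasing $\omega_n$ we may assume $\omega_n\Gamma_n(\theta)\to0$. Define $T$ by $e^{-T}=\max(\eta,\omega_n\Gamma_n(\theta))$. Then $1\ll T\le L$ and $\theta\Lambda_n(T+\log\omega_n)\le1$. The last bound in \eqref{LM} gives
$$M:=M_n(T)\to0 .$$
We have to prove $e^T\Im\Sigma\cvP0$. Fix $\rho_+\in(\rho(E),\theta)$ and $\delta\in(0,1)$ with $\rho\le\rho_+$ on $[E-3\delta,E+3\delta]$. For $s\in\R$, put
$$\phi_s(y):=\min(e^{-s/2},e^{s/2}y)=\sqrt y\,e^{-|s+\log y|/2}.$$
These functions are nondecreasing, concave and subadditive, and $\int_\R\phi_s(y)\ud s=4\sqrt y$. For complex $\sigma$, put
$$w(\sigma):=\one_{|\sigma|\le\delta}+C_0(1+|\sigma|)^{-1/2}\one_{|\sigma|>\delta},$$
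where $C_0\ge1$ is fixed in the proof of Claim \ref{cl:diag}.

Let $|B|=p\le n$ and $G=G_B$. Let $\xi=(\xi_l)_{l\in B}$ be independent of $H_B$, with i.i.d.\ entries distributed as $h\one_{|h|\le1}$. We study $\sigma_p:=\langle\xi,G\xi\rangle$ through
$$u_p(s):=\E\big[w(\sigma_p)\phi_s(\Im\sigma_p)\big],\quad U:=\max_{p\le n}\|u_p\|_{L^2(-\infty,T)},\quad W:=\max_{p\le n}\E\sqrt{\eta+\Im\sigma_p}.$$
By Lemma \ref{lem:apriori}(i), $\E\Im\sigma_p\le C$. Hence $U$ and $W$ are finite, and
\begin{equation}\label{left}
u_p(s)+\E\phi_s(\Im\sigma_p)\le Ce^{s/2}.
\end{equation}
The next three claims deal with the average over a row, the average over a diagonal entry, and the large entries.

\begin{Claim}\label{cl:row}
There is a function $\widetilde w(x)=(1+o(1))\one_{x\le\delta/2}+Cx^{-1/2}\one_{x>\delta/2}$ such that, for $s\ge-4L$ and $l\in B$,
\begin{align*}
u_p(s)&\le n\,\E\big[\widetilde w(\xi_l^2|G_{ll}|)\,\phi_s(\xi_l^2\Im G_{ll})\big]+Cn^{-8},\\
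\E\phi_s(\Im\sigma_p)&\le n\,\E\,\phi_s(\xi_l^2\Im G_{ll}).
\end{align*}
\end{Claim}

\begin{proof}
Let $\E_\pm$ denote the average over the signs of the $\xi_l$. The variable $Q=\Im\sigma_p\ge0$ has $\E_\pm Q=q:=\sum_l\xi_l^2\Im G_{ll}$, and $\E_\pm Q^2\le3q^2$ because $\Im G\ge0$. Hence
$$\E_\pm\phi_s(Q)\le\phi_s(q)\le\sum_l\phi_s(\xi_l^2\Im G_{ll}),\qquad \E_\pm\phi_s(Q)^2\le3\phi_s(q)^2 .$$
This proves the second inequality. With $w=w(\sigma_p)$, Cauchy--Schwarz gives
$$\E_\pm[w\,\phi_s(Q)]\le\Omega\sum_l\phi_s(\xi_l^2\Im G_{ll}),\qquad
\Omega:=\min\Big(1+2\sqrt{\E_\pm(w-1)_+^2},\ 2\sqrt{\E_\pm w^2}\Big).$$
Since $\phi_s\le n^2$, the event $\Tr|G|>CnL$ of Lemma \ref{lem:apriori}(iii) contributes at most $Cn^{-8}$. Outside it, condition on $G$ and $|\xi_l|$, and let $x=\xi_l^2|G_{ll}|$. Write $\sigma_p=\xi_l^2G_{ll}+2\xi_lb+\sigma'$, where $b$ and $\sigma'$ do not involve $\xi_l$. Then $\E|\sigma'|\le C\eps^2L$. The Ward identity $\sum_j|G_{lj}|^2=\Im G_{ll}/\eta$ gives $\E|b|^2\le\eps^2|G_{ll}|$. So, conditionally,
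$$\Pp\big(|\sigma_p-\xi_l^2G_{ll}|>\tau\big)\le C\eps^2(L/\tau+x/\tau^2).$$
If $x\le\delta/2$, the choice $\tau=\delta/2$ gives $\E(w-1)_+^2=o(1)$. If $x>\delta/2$, the choice $\tau=x/2$ gives $\E w^2\le C/x$. By Jensen's inequality, the conditional mean of $\Omega$ is at most $\widetilde w(x)$.
\end{proof}

For $a\ge0$ and $s,t\in\R$, we put $\chi_a(s,t):=\one_{|s-t|\le2a\le s+t}$ and
$$e_a(s,t):=e^{-|s-t-2a|/4}+e^{-|s-t+2a|/4}+e^{-|s+t-2a|/4}.$$

\begin{Claim}\label{cl:diag}
Let $V$ have density $\rho$. Let $\Im\sigma\ge0$, $y=\eta+\Im\sigma$, $\mathsf G=(V-z-\sigma)^{-1}$, and let $h$ be a number with $|h|=e^{-a}\le1$. Uniformly in $\sigma$, $a$ and $s$,
\begin{align*}
\E\,\phi_s(h^2\Im\mathsf G)&\le C|h|\,w(\sigma)\sqrt y,\\
\E\big[\widetilde w(h^2|\mathsf G|)\phi_s(h^2\Im\mathsf G)\big]&\le|h|\,w(\sigma)\int_\R\big[(\rho_++o(1))\chi_a+Ce_a\big](s,t)\,\phi_t(y)\ud t .
\end{align*}
\end{Claim}

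\begin{proof}
Put $y=e^{-r}$, $v=V-E_n-\Re\sigma$, $R=|v-\ii y|$, $b=|h|\sqrt{ye^s}$ and $q=\max(y,h^2)$. The two left-hand sides equal $|h|\sqrt y$ times
$$\mc J_0:=b^{-1}\E\min(1,b^2/R^2),\qquad \mc J:=b^{-1}\E\big[\widetilde w(h^2/R)\min(1,b^2/R^2)\big].$$
We have $\chi_a(s,r)=\one_{q\le b\le1}$. The three terms of $e_a(s,r)$ are $\min(x,1/x)^{1/2}$ for $x=b$, $b/h^2$ and $b/y$. By (a) and the inequality $1+|\sigma|\le(1+|v+\Re\sigma|)(1+R)$, the density of $v$ is at most
\begin{equation}\label{dens}
C_1(1+|\sigma|)^{-1/2}(1+R)^{1/2}(1+|v+\Re\sigma|)^{-3/2},
\end{equation}
where $C_1$ depends only on $\rho$ and $E$. We fix $C_0=\max(1,9C_1/(4\rho_+))$ and write $w=w(\sigma)$.

Suppose $b>1$. Then $\min(1,b^2/R^2)(1+R)^{1/2}\le\sqrt{2b}$, so $\mc J_0+\mc J\le Cwb^{-1/2}$.

Suppose $b\le1$. Then $\min(1,b^2/R^2)(1+R)^{1/2}\le\sqrt2\min(1,(b/|v|)^{3/2})$, whose integral is less than $9b$. So $\mc J_0\le4\rho_+w$ if $|\sigma|>\delta$. If $|\sigma|\le\delta$, the density of $v$ is at most $\rho_+$ on $[-\delta,\delta]$, so $\mc J_0\le4\rho_++b/\delta^2$. This proves the first inequality. For the second we distinguish two cases.
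\begin{itemize}
\item If $q\le b\le1$, then by \eqref{dens},
$$\mc J\le(1+o(1))\mc J_0+\frac Cb\,\Pp(R<2h^2/\delta)\le w\big(4\rho_++o(1)+Cb+Ch^2/b\big).$$
\item If $b\le q\wedge1$, we use $\widetilde w(h^2/R)\le C\min(1,(R/q)^{1/2})$, which holds since $R\ge y$. It gives $\widetilde w(h^2/R)(1+R)^{1/2}\le C(R/(q\wedge1))^{1/2}$. Moreover $\min(1,b^2/R^2)R^{1/2}\le b^{1/2}\min(1,(b/|v|)^{3/2})$. Hence $\mc J\le Cw\,(b/(q\wedge1))^{1/2}$.
\end{itemize}
In all cases $\mc J\le w\,[(4\rho_++o(1))\chi_a+Ce_a](s,r)$. For $s\ge0$, the function $\chi_a(s,\cdot)$ is the indicator of $[|s-2a|,s+2a]$, and it vanishes for $s<0$. Therefore
$$4\chi_a(s,r)\le\int\chi_a(s,t)e^{-|t-r|/2}\ud t+4e_a(s,r),\qquad e_a(s,r)\le\int e_a(s,t)e^{-|t-r|/2}\ud t .$$
We conclude with $\sqrt y\,e^{-|t-r|/2}=\phi_t(y)$.
\end{proof}

\begin{Claim}\label{cl:big}
Let $S$ be the connected component of $l$ in the graph on $B$ whose edges are the pairs with $|h_{ij}|>1$. For any number $h$ and any $s$,
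$$\E\big[\phi_s(h^2\Im G_{ll});\ |S|\ge2\big]\le C|h|\,\eps^2W .$$
\end{Claim}

\begin{proof}
Condition on $S$, and define $\Sigma_{ij}$ and $y_i$, for $i,j\in S$, with respect to $B\setminus S$. A nonnegative matrix of size $|S|$ is at most $|S|$ times its diagonal. So \eqref{schur} gives $\Im G_{ll}\le|S|\sum_{i\in S}y_i|G_{il}|^2$. By Lemma \ref{lem:apriori}(ii), the mean of $\phi_s(c^2|G_{il}|^2)$ over $V_i,V_l$ is at most $Cc$ for all $c>0$. The mean of $\phi_s(h^2\Im G_{ll})$ over $(V_i)_{i\in S}$ is thus at most $C|h||S|^{1/2}\sum_{i\in S}\sqrt{y_i}$.

Given $S$, the matrix $H_{B\setminus S}$ keeps its law. The row joining $i$ to $B\setminus S$ is independent of it, and is conditioned to have no entry of modulus $>1$, an event of probability at least $1/2$. Hence $\E[\sqrt{y_i}\,|\,S]\le2W$. Finally, $|S|$ is dominated by the size of a binomial Galton--Watson tree with mean offspring at most $\eps^2$, so $\E[|S|^2;|S|\ge2]\le C\eps^2$.
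\end{proof}

We now combine the claims. Put $g(t):=e^{-T/2}e^{-|t-T|/2}$. Since $\eta\le e^{-T}$,
$$\bar u(t):=\E\big[w(\sigma_{p-1})\phi_t(\eta+\Im\sigma_{p-1})\big]\le u_{p-1}(t)\one_{t\le T}+Cg(t).$$
We split the expectations of Claim \ref{cl:row} into three parts.
\begin{itemize}
\item If $|\xi_l|<e^{-T}$, we use $\phi_s(y)\le e^{s/2}y$ and $\E\Im G_{ll}\le C$. For $s\le T$ this contributes at most $CMg(s)$.
\item If $|\xi_l|\ge e^{-T}$ and $|S|\ge2$, we use Claim \ref{cl:big}.
\item If $|\xi_l|\ge e^{-T}$ and $|S|=1$, then $G_{ll}=(V_l-z-\sigma)^{-1}$ for a copy $\sigma$ of $\sigma_{p-1}$ independent of $V_l$. We drop the condition $|S|=1$ and use Claim \ref{cl:diag}.
\end{itemize}
Let $\mc K$ and $\mc E$ be the operators with kernels $\int_{[0,T]}\chi_a\,m(\mathrm da)$ and $\int_{[0,T]}e_a\,m(\mathrm da)$. For $-4L\le s\le T$ we get
\begin{align}
u_p(s)&\le(\rho_++o(1))\,\mc K\bar u(s)+C\mc E\bar u(s)+CM\big(g(s)+\eps^2W\big)+Cn^{-8},\label{rec}\\
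\E\phi_s(\Im\sigma_p)&\le CM\big(\|\bar u\|_{L^1}+g(s)+\eps^2W\big).\label{crude}
\end{align}
By \eqref{left}, the region $s<-4L$ contributes $O(n^{-2})=o(e^{-T/2})$ to all the norms below. In particular $\|\bar u\|_{L^1}\le C(\sqrt L\,U+e^{-T/2})$. Integrate \eqref{crude} in $s$, use $\phi_s\le e^{-s/2}$ for $s>T$, and absorb the term $CM\eps^2LW$. This gives $W\le CL(\sqrt L\,U+e^{-T/2})$. Since $\eps^2L^2\le C$, the term $M\eps^2W$ of \eqref{rec} has norm at most $CM(U+e^{-T/2})$ in $L^2(-4L,T)$. The same bound holds for $\mc E\bar u$, because $\|\mc E\|\le24M$, and for $Mg$.

The kernel of $\mc K$ vanishes unless $s,t\ge0$, and is at most $K_n$. So $\mc K$ has norm at most $1/\theta$ on $L^2(0,T)$. Moreover $\|\mc K(\cdot,t)-\mc K(\cdot,t')\|_{L^2}\le M\sqrt{2|t-t'|}$ for $t,t'\ge0$. Averaging over $t'\in[T-A,T]$ gives, for any fixed $A$,
$$\|\mc K(\cdot,t)\|_{L^2(0,T)}\le\frac1{\theta\sqrt A}+M\sqrt{2(A+|t-T|)} .$$
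Hence $\|\mc Kg\|_{L^2(0,T)}=o(e^{-T/2})$. Taking $L^2$ norms in \eqref{rec}, we obtain
$$U\le(\rho_+/\theta+o(1))\,U+o(e^{-T/2}),$$
so that $U=o(e^{-T/2})$. Since $u_p\ge e^{-1/2}u_p(T)$ on $[T-1,T]$, it follows that
$$\E\big[w(\sigma_p)\min(1,e^T\Im\sigma_p)\big]=e^{T/2}u_p(T)\longrightarrow0 .$$
With probability tending to one, $\Sigma=\sigma_p$ and, by \eqref{small}, $w(\sigma_p)=1$. \qed

\subsection{Proof of Proposition \ref{prop:low}}
Fix $\rho_-\in(0,\rho(E))$, with $\rho_->\theta$ in case (ii). Fix $\delta\in(0,1/2)$ with $\rho\ge\rho_-$ on $[E-4\delta,E+4\delta]$. We write $\Pp_B$ for the probability given $H_B$.

A site $i\notin B$ is \emph{regular} if $|\Sigma_{ii}|\le\delta$ and $\bh_i$ has no entry of modulus $>1$. In that case $y_i\le2\delta$, and $V_i-E_n-\Re\Sigma_{ii}$ has conditional density at least $\rho_-$ on $[-2\delta,2\delta]$. A pair $\{i,j\}$ is \emph{bad} if both sites are regular and
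$$\max(|h_{ij}|,|\Sigma_{ij}|)>\sqrt{y_iy_j}.$$

\begin{Claim}\label{cl:pair}
A given pair is bad with probability at most $C/(n\eta)$.
\end{Claim}

\begin{proof}
Let $F=h_{ij}-\Sigma_{ij}$. One of the two signs of $h_{ij}$ gives $|F|\ge\max(|h_{ij}|,|\Sigma_{ij}|)$. So it is enough to bound the probability that $i,j$ are regular and $|F|^2>y_iy_j$.

We have $\Pp(|h_{ij}|>\delta)\le C/n$. With truncated rows, $\E|\Sigma_{ij}|^2\le\eps^4n^{-2}\E\Tr|G_B|^2\le C/(n\eta)$. This disposes of the case $|F|>2\delta$.

If $y_iy_j<|F|^2\le4\delta^2$, choose $r_i\in[y_i,2\delta]$ and $r_j\in[y_j,2\delta]$ with $r_ir_j=|F|^2$. Put $v_i=V_i-E_n-\Re\Sigma_{ii}$ and $G=G_{B\cup\{i,j\}}$. On the rectangle $|v_i|\le r_i$, $|v_j|\le r_j$, whose area is $4|F|^2$,
$$|G_{ij}|=\frac{|F|}{|(v_i-\ii y_i)(v_j-\ii y_j)-F^2|}\ge\frac1{3|F|}.$$
The mean of $|G_{ij}|^2$ over $V_i,V_j$ is thus at least $4\rho_-^2/9$. But $\E|G_{ij}|^2\le C/(n\eta)$, by the Ward identity, exchangeability and Lemma \ref{lem:apriori}(i).
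\end{proof}

A site $i$ is \emph{good} if it is regular and $\Pp(\{i,j\}\text{ is bad}\,|\,H_B,\bh_i)\le(n\eta)^{-3/4}$. By \eqref{small}, Claim \ref{cl:pair} and Markov's inequality, there is an event $\mc N$, depending only on $H_B$, such that $\Pp(\mc N)\to1$ and $\Pp_B(i\text{ is good})\to1$ uniformly on $\mc N$.

\begin{Claim}\label{cl:step}
Fix $\beta\in(0,1/2)$. For $n$ large and all $x,x'>0$, the event
$$\mc B=\mc N\cap\{\Pp_B(y\le x)\ge\beta\}\cap\{\Pp_B(y>x')\ge\beta\}$$
has probability at most $C_\beta/\Psi(x,x')$, where $\Psi(x,x'):=n\,\E\min\big(1,\,h^2/x,\,|h|\sqrt{x'/x}\big)$.
\end{Claim}

\begin{proof}
Put $f(t)=\E\min(1,h^2t/x)$, $G=G_{B\cup\{i\}}$ and $\mc S=\sum_{l\in B\cup\{i\}}f(\Im G_{ll})$. Suppose that $\mc B$ holds and that $i$ is good. With conditional probability at least $\beta/2$, a further site $j$ is regular, has $y_j\le x$, and does not form a bad pair with $i$. Extend $\bh_j$ by $0$ at $i$. Then \eqref{schur2} and $|G_{ii}|\le1/y_i$ give
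$$\langle\bh_j,(\Im G)\bh_j\rangle\le y_j+|\Sigma_{ij}|^2/y_i\le2x .$$
By Lemma \ref{lem:anti}, this forces $\mc S\le C_\beta$, whatever the value of $V_i$. By exchangeability,
$$C_\beta\ge\E[\mc S;\,\mc S\le C_\beta]\ge(n-1)\,\E\big[f(\Im G_{ii});\ \mc B,\ i\text{ is good},\ y_i>x'\big].$$
On $\mc B$, the last two conditions hold with conditional probability at least $\beta/2$. It remains to integrate over $V_i$. For $x'<y\le2\delta$,
$$\int_{-2\delta}^{2\delta}\min\Big(1,\frac{h^2y}{x(v^2+y^2)}\Big)\ud v\ge\max_{y\le r\le2\delta}\min\Big(2r,\frac{h^2y}{xr}\Big)\ge\min\Big(2\delta,\frac{h^2}x,|h|\sqrt{\frac{x'}x}\Big),$$
as one sees by taking $r$ as close as possible to $|h|\sqrt{y/x}$.
\end{proof}

{\bf Proof of (i).} Let $x_k=2^{-k}e^{-T_n}$. Suppose $\Pp_B(y\le x_1)\ge\beta$, and take the largest $k$ with $\Pp_B(y\le x_k)\ge\beta$. Then $x_k\ge\eta$ and $\Pp_B(y>x_k/2)\ge\beta$. Since $\Psi(x_k,x_k/2)\ge\frac12M_n(\log\frac1{x_k})$ and $M_n$ is nondecreasing, Claim \ref{cl:step} and a sum over $k$ give
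$$\Pp\big(\Pp_B(y\le x_1)\ge\beta\big)\le\Pp(\mc N^c)+C_\beta\int_{[T_n,L]}\frac{\mathrm dt}{M_n(t)}\longrightarrow0 .$$
As $\beta$ is arbitrary, (i) follows.

\medskip
For (ii) we use the kernel
$$K^\delta(s,t):=n\,\E\big[|h|;\ e^{-(s+t)/2}\le|h|\le\delta e^{-|s-t|/2}\big],$$
whose norm on $L^2(0,T)$ is denoted by $\Lambda^\delta(T)$.

\begin{Claim}\label{cl:path}
Let $T\le L$ satisfy $\rho_-\Lambda^\delta(T)\ge1+c$ for a fixed $c>0$, and put $x=e^{-T}L^{-5}$. If $\beta>0$ and $(1-6\beta)(1+c)>1$, then the event $\mc B=\mc N\cap\{\Pp_B(y>x)\le\beta\}$ has probability tending to $0$.
\end{Claim}

\begin{proof}
We add to $B$ new sites $1,\dots,J$, with $J=\lceil L^2\rceil$, and put $B_j=B\cup\{1,\dots,j\}$. Note that $J^2xe^T\to0$. Let $K^\delta$ act on $L^2(0,T)$. By Schur's test there is $s_1\in[0,T]$ with
\begin{equation}\label{start}
\big((K^\delta)^{J-1}\one\big)(s_1)\ge\tfrac12\Lambda^\delta(T)^{J-1}.
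\end{equation}
We add $-\ii e^{-s_1}$ to the diagonal entry of site $1$, and denote by $G_j$ the resolvent at $z$ of the resulting matrix on $B_j$. It is symmetric and $\Im G_j\ge0$. Let $A_j$ be the corresponding $j\times j$ matrix in \eqref{schur}.

We compare $A_j$ with the tridiagonal matrix $\widehat A_j$ with off-diagonal entries $h_{i,i+1}$ and diagonal entries $V_i-E_n-\Re\Sigma_{ii}-\ii e^{-s_1}\one_{i=1}$. Write $g_j:=\widehat A_j^{-1}(j,j)=(v_j-\ii e^{-s_j})^{-1}$. Then
\begin{equation}\label{chain}
\begin{aligned}
e^{-s_{j+1}}&=h_{j,j+1}^2\Im g_j=h_{j,j+1}^2|g_j|^2e^{-s_j},\\
v_{j+1}&=V_{j+1}-E_n-\Re\Sigma_{j+1,j+1}-h_{j,j+1}^2\Re g_j .
\end{aligned}
\end{equation}
Let $\mc A$ be the event that the following conditions hold for all $j\le J$.
\begin{enumerate}
\item[(R$_j$)] The site $j$ is good, $y_j\le x$, $|\Sigma_{ij}|\le x$ for $1\le i<j$, and $|h_{ij}|\le x$ for $1\le i<j-1$.
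\item[(R$'_j$)] If $j\ge2$, then $h_{lj}^2\Im G_{j-1}(l,l)\le2x$ for all $l\in B_{j-2}$.
\item[(P$_j$)] If $j<J$, then $s_{j+1}\in[0,T]$ and $0<|h_{j,j+1}|\le\delta e^{-|s_j-s_{j+1}|/2}$.
\end{enumerate}

\emph{Step 1: the tridiagonal approximation.} We show that (R$_i$) for $i\le j$ and (P$_i$) for $i<j$ imply, almost surely,
\begin{equation}\label{approx}
\|A_j^{-1}\|\le2Je^T,\qquad \Im G_j(j,j)\ge\tfrac12\Im g_j .
\end{equation}
For $i\le j$, the numbers $1/\widehat A_j^{-1}(i,i)$ and $1/g_i$ differ by a real number, since $\widehat A_j$ is real beyond the index $i$. So $|\widehat A_j^{-1}(i,i)|\le e^{s_i}$. For $l\le i$, by \eqref{chain},
$$|\widehat A_j^{-1}(l,i)|=|\widehat A_j^{-1}(i,i)|\prod_{l\le k<i}|h_{k,k+1}g_k|=|\widehat A_j^{-1}(i,i)|\,e^{(s_l-s_i)/2}.$$
Hence $\|\widehat A_j^{-1}\|\le Je^T$, and the last column of $\widehat A_j^{-1}$ has squared norm at most $Je^T\Im g_j$. Moreover $\|A_j-\widehat A_j\|\le2Jx$. The Neumann series gives the first bound in \eqref{approx}, as well as $|G_j(j,j)-g_j|\le4J^2xe^T\Im g_j$, which implies the second.

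\emph{Step 2: a lower bound on $\Pp(\mc A)$.} Fix $H_B$ in $\mc B$. At stage $j$ we first reveal the entries $h_{lj}$, $l\in B_{j-2}$ (the row $\bh_1$ if $j=1$), and then the pair $(V_j,h_{j,j+1})$. We condition on a past in which all earlier conditions hold.

The earlier sites are good, so (R$_j$) fails with probability at most $\beta+o(1)+JL^{-3}\le2\beta$. Let $\xi=(h_{lj})_{l\in B_{j-2}}$, extended by $0$ at $j-1$. Under (R$_j$), by \eqref{schur2} and \eqref{approx},
$$\langle\xi,(\Im G_{j-1})\xi\rangle\le x+2Je^T\cdot4Jx^2\le2x .$$
We apply L\'evy's inequality \eqref{levy} to the vectors $h_{lj}(\Im G_{j-1})^{1/2}\mathbf e_l$, where $(\mathbf e_l)$ is the standard basis. It shows that (R$'_j$) fails with probability at most $4\beta$.

Next, $|\Sigma_{jj}|\le\delta$, and (P$_{j-1}$) gives $h_{j-1,j}^2|g_{j-1}|\le\delta$. So $v_j$ has conditional density at least $\rho_-$ on $[-\delta,\delta]$. Given $h=h_{j,j+1}$, the variables $v_j$ and $t=s_{j+1}$ are related by
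$$v_j^2+e^{-2s_j}=h^2e^{t-s_j}.$$
Each $t$ with $e^{-(s_j+t)/2}<|h|\le\delta e^{-|s_j-t|/2}$ comes from two values of $v_j$ in $[-\delta,\delta]$, at which $|\mathrm dv_j/\mathrm dt|\ge\frac12|h|e^{(t-s_j)/2}$. Therefore, conditionally, for $t\in[0,T]$,
$$\Pp\big((\mathrm P_j),\ s_{j+1}\in\mathrm dt\big)\ge\frac{\rho_-}n\,K^\delta(s_j,t)\,e^{(t-s_j)/2}\ud t .$$
We multiply these bounds. The exponentials telescope to at least $e^{-T/2}\ge n^{-1/2}$, and \eqref{start} gives
\begin{equation}\label{lowA}
\Pp(\mc A)\ge\frac{\Pp(\mc B)}{2\sqrt n}\,(1-6\beta)^J\Big(\frac{1+c}n\Big)^{J-1}.
\end{equation}

\emph{Step 3: an upper bound on $\Pp(\mc A)$.} On $\mc A$, by \eqref{chain} and \eqref{approx},
$$h_{j,j+1}^2\Im G_j(j,j)\ge e^{-T}/2>2x .$$
Together with (R$'_{j+1}$), this shows that $j$ is the unique maximizer of $l\mapsto h_{l,j+1}^2\Im G_j(l,l)$ on $B_j$.

Consider the following walk on $B_J$, started at $J$. Delete the current site $i$, compute the resolvent $G$ of what remains, and move to the unique maximizer of $h_{li}^2\Im G_{ll}$; stop if there is no unique maximizer. On $\mc A$ its first $J-2$ moves go to $J-1,\dots,2$. The sites other than $1$ and $J$ are exchangeable, and the rule does not use their labels. So all sequences of $J-2$ distinct such sites are equally likely, and
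$$\Pp(\mc A)\le(n-1)^{-(J-2)} .$$
With \eqref{lowA}, this gives $\Pp(\mc B)\le Cn^{3/2}[(1-6\beta)(1+c)]^{-J}\to0$.
\end{proof}

{\bf Proof of (ii).} We may argue along subsequences, and assume $\Gamma_n(\theta)L^{-12}\ge\eta$, since $y\ge\eta$. Put $e^{-T_0}=\Gamma_n(\theta)$, $T_1=T_0+2\log L$ and $T=T_0+3\log L\le L$. If $M_n(T_1)\ge\mu L^2$ for some $\mu>0$, then (i) applies with $T_1$ and we are done. So assume $M_n(T_1)\ll L^2$. We claim that
\begin{equation}\label{super}
\rho_-\Lambda^\delta(T)\ge1+c\quad\text{for some }c>0 .
\end{equation}
Suppose first that $m([0,T_1])\ge\mu>0$. For each fixed $A$, we have $K^\delta\ge m([A/2+\log\frac1\delta,T_1])\ge\mu-o(1)$ on $[T_1,T_1+A]^2$. Hence $\Lambda^\delta(T)\to\infty$.

Suppose next that $m([0,T_1])\to0$. Then $M_n(T_0)\le m([0,T_1])+M_n(T_1)/L^2\to0$. For $s\le T_0$,
$$\int_0^{T_0}(K_n-K^\delta)(s,t)\ud t\le2M_n(T_0)+4\log(1/\delta)\,M_n(T_0).$$
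The first term accounts for $|h|<e^{-(s+t)/2}$, and the second for the other values with $\delta<|h|e^{|s-t|/2}\le1$. So $\Lambda^\delta(T)\ge\Lambda_n(T_0)-o(1)=1/\theta-o(1)$. This proves \eqref{super}.

Put $x=e^{-T}L^{-5}$ and $x_0=xL^{-4}=\Gamma_n(\theta)L^{-12}$. By Claims \ref{cl:path} and \ref{cl:step}, for all small $\beta$,
$$\Pp\big(\Pp_B(y\le x_0)\ge\beta\big)\le o(1)+\frac{C_\beta}{\Psi(x_0,x)} .$$
For every fixed $A\ge1$,
$$\Psi(x_0,x)\ge\int_{[0,T]}\min(e^a,L^2)\,m(\mathrm da)\ge\min(e^A/A,L)\int_{[A,T]}a\,m(\mathrm da).$$
Schur's test gives $4\int_{[0,T]}a\,m(\mathrm da)\ge\Lambda^\delta(T)\ge1/\rho_-$, while $m([0,A])\to0$. Hence $\Psi(x_0,x)\to\infty$, and $\Pp(y\le x_0)\to0$. \qed

\section{Size of the eigenvectors}\label{sec:vec}

Take $B=\{2,\dots,n\}$, and let $\Sigma$ be the self-energy of site $1$. The eigenvalues of $H_n$ are almost surely simple, by \eqref{minami}. Those with $\psi_k(1)\ne0$ are the real solutions of $x+\Sigma(x)=V_1$, and the residue of $G_{11}$ gives $\psi_k(1)^{-2}=1+\Sigma'(\lambda_k)$. Changing variables from $V_1$ to $x$, we get the spectral averaging formula
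\begin{equation}\label{avg}
\E\sum_k\psi_k(1)^2\Phi(\lambda_k,V_1)=\int\E\big[\rho(x+\Sigma(x))\,\Phi(x,x+\Sigma(x))\big]\ud x .
\end{equation}
Here $\Phi\ge0$ may also depend on the entries other than $V_1$.

Let $x=x_n\to E$ be real, and let $d$ be its distance to the spectrum of $H_B$. By \eqref{minami}, $1/(nd)$ is tight. The spectral theorem gives, for all $\eta\ge1/n$,
\begin{equation}\label{real}
\frac{\Im\Sigma(x+\ii\eta)}\eta\le n\Im\Sigma(x+\ii/n)\le\Sigma'(x)\le\Big(1+\frac1{(nd)^2}\Big)\,n\Im\Sigma(x+\ii/n).
\end{equation}
Likewise $|G_B(x)|\le(1+\frac1{nd})|G_B(x+\ii/n)|$, so $\Sigma(x)\cvP0$ by \eqref{small}. By \eqref{avg}, the denominator of \eqref{defN} is then equivalent to $n|I_n|\rho(E)$, and for any Borel sets $\mc U_n$,
\begin{equation}\label{transfer}
\Pp(N_n\in\mc U_n)\le C\sup_{x\in I_n}\Pp\big(1+\Sigma'(x)\in\mc U_n\big).
\end{equation}

{\bf Proof of Theorem \ref{th:vec}.} By \eqref{transfer}, it is enough to prove the two bounds for $1+\Sigma'(x_n)$, along any sequence $x_n\to E$. The upper bound follows from \eqref{real} and Proposition \ref{prop:up} with $\eta=1/n$. For the lower bound, \eqref{real} gives $1+\Sigma'(x_n)\ge y/\eta$, and we use Proposition \ref{prop:low}(ii) with $\eta=L^4/n$. \qed

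\medskip
{\bf Proof of the tightness in Theorem \ref{th:trans}.} By \eqref{LM} and transversality, $\Gamma_n(\theta)=O(e^{-T_n})$ for every $\theta$. Since $\omega_n$ is arbitrary in Proposition \ref{prop:up},
\begin{equation}\label{tightup}
e^{T_n}\Im\Sigma(x_n+\ii\eta)\ \text{ is tight, uniformly in }\eta\in[1/n,e^{-T_n}].
\end{equation}
Let $\omega_n\to\infty$ slowly. Apply Proposition \ref{prop:low}(i) with $T_n+\log\omega_n$ and $\eta=\omega_n/n$. With \eqref{real}, it gives $1+n\Im\Sigma(x_n+\ii/n)\ge ne^{-T_n}/(2\omega_n^2)$ with probability tending to one. Since $ne^{-T_n}\to\infty$,
\begin{equation}\label{tightlow}
e^{-T_n}/\Im\Sigma(x_n+\ii/n)\ \text{ is tight.}
\end{equation}
We conclude with \eqref{real} and \eqref{transfer}. \qed

\section{Local statistics of the eigenvalues}\label{sec:stat}

\subsection{Proof of Theorem \ref{th:poisson}}
We keep the notation of Section \ref{sec:vec}. Choosing $\omega_n\to\infty$ with $\omega_nn\Gamma_n(\theta)\to0$, we get $N_n\cvP1$ and $\Sigma'(x_n)\cvP0$ for every $x_n\to E$.

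Fix $u\in\R$ and put $x=E+u/n$. Let $\Xi'$ be the rescaled spectrum of $H_B$. Let $\Xi^u$ be that of $H_n$ with $V_1$ replaced by $x+\Sigma(x)$. We first show that for $f\in C^1_c(\R)$,
\begin{equation}\label{palm}
\Xi_n(f)-\Xi'(f)\cvP0,\qquad \Xi^u(f)-\Xi'(f)\cvP f(u).
\end{equation}
Let $z=E+\zeta/n$ with $\Im\zeta>0$. Since $\det(H_n-z)=(V_1-z-\Sigma(z))\det(H_B-z)$,
$$\int\frac{(\Xi_n-\Xi')(\mathrm dt)}{t-\zeta}=-\partial_\zeta\log(V_1-z-\Sigma(z))=\frac{1+\Sigma'(z)}n\,G_{11}(z).$$
This tends to $0$ in probability, because $|\Sigma'(z)|\le C_\zeta\Sigma'(x)$ and $G_{11}(z)$ is tight. For $\Xi^u$, the ratio of the determinants is $(x-z)(1+q)$, with $q=\langle\bh_1,G_B(x)G_B(z)\bh_1\rangle$. We have $|q|\le C_\zeta\Sigma'(x)$, locally uniformly in $\zeta$. By Cauchy's formula, the Stieltjes transform of $\Xi^u-\Xi'-\delta_u$ also tends to $0$ in probability.

By interlacing, both signed measures have distribution functions bounded by $2$. The functions $(t-\zeta)^{-2}$, $\zeta\notin\R$, span a dense subspace of the functions in $L^1(\R)$ with zero integral, since a bounded function orthogonal to them has a constant Poisson extension. Approximating $f'$ and integrating by parts gives \eqref{palm}.

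Now let $f\ge0$ and $\mc L_n(t)=\E e^{-t\Xi_n(f)}$. By exchangeability and \eqref{avg},
\begin{align*}
-\mc L_n'(t)&=n\,\E\sum_k\psi_k(1)^2f(n(\lambda_k-E))\,e^{-t\Xi_n(f)}
=\int f(u)\,\E\big[\rho(x+\Sigma(x))\,e^{-t\Xi^u(f)}\big]\ud u\\
&=\rho(E)\,\mc L_n(t)\int f(u)e^{-tf(u)}\ud u+o(1),
\end{align*}
uniformly in $t\in[0,1]$, by \eqref{palm} and dominated convergence. Therefore $\mc L_n(1)\to\exp(-\rho(E)\int(1-e^{-f}))$, which is the Laplace functional of the Poisson process. \qed

\subsection{End of the proof of Theorem \ref{th:trans}}
Take $z=E+\ii/n$ and $B=\{3,\dots,n\}$. For $i=1,2$, put $u_i=y_i^{-1/2}(\Im G_B)^{1/2}\bh_i$. By \eqref{tightlow}, $\|u_i\|^2=1-1/(ny_i)\cvP1$. Let $P$ be the spectral projector of $H_B$ on $[E-R/n,E+R/n]$. Then
$$\|(1-P)u_1\|^2\le\frac{2\Im\Sigma_{11}(E+\ii R/n)}{R\,y_1}.$$
The estimates \eqref{tightup} and \eqref{tightlow} hold for $|B|=n-2$ as well. So we can fix $R$ such that $\E\|Pu_1\|^2\ge1/2$ for large $n$. Given $H_B$, the vectors $u_1,u_2$ are i.i.d. With $\mc C=\E[u_1u_1^{\mathsf T}|H_B]$,
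\begin{equation}\label{overlap}
\tfrac14\le(\E\Tr P\mc C)^2\le\E\Tr P\cdot\E\Tr\mc C^2\le CR\;\E\langle u_1,u_2\rangle^2 .
\end{equation}

We now evaluate Minami's determinant \cite{Mi} exactly. Let $f(t)=1/(1+t^2)$, and let $\Delta$ be the determinant of the block $\{1,2\}$ of $\Im(H_n-z)^{-1}$. Then
$$\E\sum_{k\ne l}f(n(\lambda_k-E))\,f(n(\lambda_l-E))=\frac{n-1}n\,\E\Delta .$$
Write $h_{12}-\Sigma_{12}=p+\ii q$ and $v_i=V_i-E-\Re\Sigma_{ii}$. Then $q^2=y_1y_2\langle u_1,u_2\rangle^2$ and
$$\Delta=\frac{y_1y_2-q^2}{|(v_1-\ii y_1)(v_2-\ii y_2)-(p+\ii q)^2|^2},$$
$$\int\Delta\ud v_2=\frac{\pi y_2\,(y_1y_2-q^2)}{(y_2v_1+pq)^2+(y_1y_2+p^2)(y_1y_2-q^2)} .$$
The total mass of $\Delta\ud v_1\ud v_2$ is therefore
$$\pi^2\sqrt{\frac{y_1y_2-q^2}{y_1y_2+p^2}}\le\pi^2\sqrt{1-\langle u_1,u_2\rangle^2}.$$
Its first marginal is a multiple of a Cauchy law whose centre and width are at most $y_1+|p|\sqrt{y_1/y_2}$ in modulus. This tends to $0$ in probability, by \eqref{small}, \eqref{tightup} and \eqref{tightlow}. The same holds for the second marginal. Since $\rho$ is bounded and continuous at $E$, \eqref{overlap} gives
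$$\limsup\E\Delta<\pi^2\rho(E)^2 .$$
By \eqref{avg} and \eqref{minami}, every limit point of $\Xi_n$ has intensity $\rho(E)$. By Fatou's lemma, its second factorial moment against $f\otimes f$ is strictly less than $(\rho(E)\int f)^2$. So it is not a Poisson process. \qed

\section{Appendix}

\subsection{A priori bounds}
We use the following published estimate. For any self-adjoint $p\times p$ matrix plus an independent i.i.d.\ diagonal with density $\rho$, the number $\mathsf N(I)$ of eigenvalues in an interval $I$ satisfies
\begin{equation}\label{minami}
\E\binom{\mathsf N(I)}k\le\frac{(\pi\|\rho\|_\infty\,p\,|I|)^k}{k!},\qquad k\ge1 .
\end{equation}
It is due to Wegner \cite{We} for $k=1$, to Minami \cite{Mi} for $k=2$, and to \cite{GV,BHS} in general. Parts (i) and (ii) of the next lemma are also standard \cite{We,AM}.

\begin{lem}\label{lem:apriori}
Let $G=G_B$ and $i,j\in B$.
\begin{enumerate}
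\item[(i)] $\E\Im G_{ii}\le\pi\|\rho\|_\infty$.
\item[(ii)] Given all entries except $V_i$ and $V_j$, $\Pp(|G_{ij}|>t)\le C/t$.
\item[(iii)] If $|B|\le n$ and $\eta\ge1/n$, then $\Pp(\Tr|G|>CnL)\le n^{-10}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $G_{ii}=(V_i-\sigma)^{-1}$ with $\sigma$ independent of $V_i$. This gives (i), and (ii) for $i=j$. For $i\ne j$, \eqref{schur} gives $G_{ij}=-F/(\alpha_i\alpha_j-F^2)$, where $F$, $\alpha_i-V_i$ and $\alpha_j-V_j$ do not depend on $V_i,V_j$. Suppose $|G_{ij}|>t$. If $|\alpha_j|\ge|F|/2$, then $|\alpha_i-F^2/\alpha_j|<2/t$, and symmetrically. If $|\alpha_i|$ and $|\alpha_j|$ are both less than $|F|/2$, then $|\alpha_i|<1/t$. Each of these events has probability at most $C/t$.

For (iii), let $\mathsf N_r$ be the number of eigenvalues within $2^r/n$ of $\Re z$, for $0\le r\le\lceil\log_2n\rceil$. By \eqref{minami}, $\mathsf N_r\le C(2^r+L)$ for all $r$, outside an event of probability $n^{-10}$. Then $\Tr|G|\le n+2n\sum_r2^{-r}\mathsf N_r\le CnL$.
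\end{proof}

\subsection{Two inequalities for symmetric variables}
L\'evy's inequality \cite[Prop.~2.3]{LT} states that independent symmetric random vectors $Y_l$ in a normed space satisfy
\begin{equation}\label{levy}
\Pp\big(\max_l\|Y_l\|>t\big)\le2\,\Pp\big(\big\|{\textstyle\sum_lY_l}\big\|>t\big).
\end{equation}
The next lemma is an inequality of Kolmogorov--Rogozin type. We prove it by Esseen's method.

\begin{lem}\label{lem:anti}
Let $A\ge0$ be a real symmetric matrix, let $\xi$ have independent symmetric entries, and put $\mc S=\sum_l\E\min(1,\xi_l^2A_{ll})$. Then $\Pp(\langle\xi,A\xi\rangle\le2)\le C/\sqrt{\mc S}$, with $C$ universal.
\end{lem}

\begin{proof}
Put $q_l=\min(1,\xi_l^2A_{ll})$ and $q=\sum_lq_l$. By Chebyshev's inequality, $\Pp(q<\mc S/2)\le4/\mc S$. Condition on the $|\xi_l|$, and let $g$ be a centered Gaussian vector with covariance $2A$. By $|\cos|\le e^{-\sin^2/2}$ and Jensen's inequality,
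$$\E_\pm e^{-\langle\xi,A\xi\rangle}=\E\prod_l\cos(\xi_lg_l)\le\sum_{l:\,q_l>0}\frac{q_l}q\,\E\exp\Big(-\frac q{2q_l}\sin^2(\xi_lg_l)\Big).$$
The density of $\xi_lg_l$ modulo $\pi$ is at most $C/\sqrt{q_l}$. So each expectation on the right is at most $C/\sqrt q$, and Markov's inequality concludes the proof.
\end{proof}

\end{document}
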